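\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\BB}{\mathbb}
\newcommand{\mf}{\mathfrak}
\newcommand{\pf}{\noindent {\it Proof. }}
\newcommand{\qed}{\nopagebreak $\qquad$ $\blacksquare$ \vskip5pt}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\Pl}{\operatorname{Pl}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cP}{{\cal P}}
\newcommand{\bff}{\mathbf f}
\newcommand{\bfv}{\mathbf v}
\newcommand{\bfw}{\mathbf w}

\begin{document}

\title{\bf The Plancherel Measure and Separation of the Series for
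Semisimple Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute in closed form the Plancherel measure of every symmetric space
$G/H$ of a connected linear semisimple Lie group.
The main step is the determination of the formal degrees of the discrete series.
We show that the $L^2$-norm of a Flensted-Jensen function unfolds to a
Gindikin-Karpelevich integral on the Riemannian form of $G/H$,
and is therefore a product of Gamma factors.
We then prove that, for all parameters including the singular ones,
the Poisson transform from a derived functor module into $L^2(G/H)$
multiplies the canonical Hermitian form by Harish-Chandra's $c$-function.
On each of the remaining series the Plancherel density is the reciprocal of a
$c$-function, multiplied by a polynomial and by hyperbolic tangents and
cotangents. This expresses the projector onto each series through Poisson
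integrals with an explicit density.
\end{abstract}

\section{Introduction}

Harish-Chandra's Plancherel theorem for a real semisimple Lie group \cite{HC}
says two things. The regular representation splits into finitely many series,
and on each series the Plancherel measure is given by an elementary formula.
The space of $L^2$-functions on a pseudo-Riemannian symmetric space $X=G/H$
also splits into series. In 1977 Gelfand and Gindikin \cite{GG} raised
the problem of describing such splittings explicitly.
The projector onto a series is an integral against the Plancherel measure,
so this measure is the first thing one wants to know.

Frenkel and Libine \cite{FL} treated the two basic examples, $SL(2,\BB R)$ and
the imaginary Lobachevski space $SL(2,\BB C)/SL(2,\BB R)$, by means of split
quaternionic analysis. They pass between different real forms of one complex
space and obtain the projectors from Poisson and Cauchy-Fueter integrals.
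The same integrals produce the Plancherel densities of $SL(2,\BB R)$.
Their discrete series projector on the imaginary Lobachevski space rests on an
exact evaluation of the norms of the discrete series functions.
In this paper we evaluate the corresponding norms and densities for all
symmetric spaces of connected linear semisimple groups.

The qualitative theory of these spaces is well developed.
The discrete series was constructed by Flensted-Jensen \cite{FJ}
and Oshima-Matsuki \cite{OM}, and Vogan \cite{V2} proved its irreducibility.
A Plancherel theorem was announced by Oshima \cite{O1}, and the general theorem
was proved by Delorme \cite{D} and by van den Ban and Schlichtkrull \cite{BS}.
(See \cite{DKKS} for a later proof and \cite{AHNS} for recent work on the
support of the measure.) In these proofs each discrete series representation
is normalized by its embedding into $L^2$, so the analogue of Harish-Chandra's
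formal degree enters as an uncomputed inner product.
Explicit measures are known for groups, for Riemannian spaces, for spaces of
rank one \cite{Fa,Mo} and for the spaces $G_{\BB C}/G_{\BB R}$ \cite{Ha}.
Neretin \cite{N} used such formulas to separate the series on $U(p,q)$ and
$GL(n,\BB C)/GL(n,\BB R)$.
The result closest to ours is due to Kr\"otz \cite{Kr}, who computed the formal
degrees of the {\em holomorphic} discrete series, allowing also non-linear
groups. Oshima \cite{O2} studied the behavior of Flensted-Jensen's functions
for large values of the parameter. To our knowledge, no general formula for
their norms has been established.

We study the discrete series first. It exists exactly when $X$ has the same rank
as its compact subspace $X_c=K/(K\cap H)$. Its members $V_\lambda$ are labeled
by regular linear forms $\lambda$ on a compact Cartan subspace.
Let $\Sigma^+$ be the system of restricted roots that are positive on $\lambda$,
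let $m_\alpha$ be the multiplicities, and put
$\lambda_\alpha=(\lambda,\alpha)/(\alpha,\alpha)$.
The $c$-function of the Riemannian form of $X$ is
\begin{equation} \label{C-formula}
C(\lambda)=\prod_{\alpha\in\Sigma^+}
\Bigl(\frac{\sqrt\pi}{|\alpha|}\Bigr)^{m_\alpha}
\frac{\Gamma\bigl(\lambda_\alpha+\frac14 m_{\alpha/2}\bigr)}
{\Gamma\bigl(\lambda_\alpha+\frac14 m_{\alpha/2}+\frac12 m_\alpha\bigr)}.
\end{equation}
Let $C_c$ be the same product formed with the multiplicities of $X_c$.
Write $\rho$, $\rho_c$ for the two half-sums of positive roots and
$\mu=\lambda+\rho-2\rho_c$.
When $\mu$ is dominant, $V_\lambda$ contains the $K$-type found by
Flensted-Jensen. We prove that every function $f$ in this $K$-type satisfies
\begin{equation} \label{norm-intro}
\int_X|f|^2\,dx=\frac{C(\lambda)}{C_c(\mu+\rho_c)}\int_{X_c}|f|^2\,dx_c
\end{equation}
(Theorem \ref{FJ-norm}). Both measures come from the metric, and there is no
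undetermined constant. The proof unfolds the left hand side into an integral
over the quotient of the Riemannian form by a maximal split torus.
A horosphere is a cross-section of that quotient, and on it the integral
becomes the one that defines $C(\lambda)$.

There are also singular members of the discrete series, for which $\mu$ is not
dominant and the $K$-type in (\ref{norm-intro}) is absent.
To include them we write $V_\lambda$ as the image of a Poisson transform
$\cP_\lambda$ defined on a derived functor module. This module carries a
canonical Hermitian form $B$, given by an integral over $K$.
Our central result is that, for every $\lambda$ and every vector $\phi$,
\begin{equation} \label{isometry-intro}
\int_X|\cP_\lambda\phi|^2\,dx
=\frac{\vol(X_c)}{C_c(\rho_c)}\cdot C(\lambda)\cdot B(\phi,\phi)
\end{equation}
(Theorem \ref{isometry}). Thus the Plancherel mass of $V_\lambda$ is a fixed
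multiple of $1/C(\lambda)$.
We deduce (\ref{isometry-intro}) from (\ref{norm-intro}) by tensoring with
finite-dimensional representations. This is the Jantzen-Zuckerman translation
principle, which Vogan and Wallach \cite{VW} used to obtain difference equations
for $c$-functions. The point here is to show that translation is compatible with
the inner product of $L^2(X)$, although the functions that it produces along the
way are not square integrable.

Finally, we turn to the series induced from a parabolic subgroup $P=MAN$.
Its parameters are a discrete series parameter $\lambda$ for $M$, a character
$\chi$ that records finitely many signs, and $\nu\in i\mf a^*$.
The Plancherel density is
\begin{equation} \label{Pl}
\Pl(\lambda,\chi,\nu)=\frac1{C(\lambda)}
\prod_{\beta\in\Delta(\mf n)}
\bigl|\langle\lambda+\rho_{\mf l}+\nu,\beta^\vee\rangle\bigr|
\prod_{\substack{\beta\in\Delta(\mf n)\\ \beta\ \mathrm{real}}}
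\Bigl|\tan\frac\pi2\bigl(\langle\rho_{\mf l}+\nu,\beta^\vee\rangle
+\epsilon_\beta\bigr)\Bigr|
\end{equation}
(Theorem \ref{plancherel}). Here $C$ is formed for $M$, and the shift
$\rho_{\mf l}$ and the parities $\epsilon_\beta\in\{0,1\}$ are defined in
Subsection \ref{parameters}.
This last step combines (\ref{isometry-intro}) with the theorem of
\cite{D,BS}, Harish-Chandra's product formula and the known Langlands parameters
of the discrete series.
We keep the finitely many constants that depend only on the normalization of
measures as symbols. We do not decide which singular $V_\lambda$ vanish;
our formulas hold whether they vanish or not.

The sections follow the order of this discussion.
In Section 2 we recall the Riemannian form of $X$ and define the Poisson
transform and the form $B$.
In Section 3 we prove (\ref{norm-intro}) and (\ref{isometry-intro}) and obtain
the discrete series projector.
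In Section 4 we compute the densities of all the series and give examples.
The Appendix lists the standard facts about $c$-functions, derived functor
modules and intertwining operators that the proofs use.

\section{Symmetric Spaces and Their Riemannian Forms}

\subsection{The Spaces $X$ and $X^d$}

Let $G$ be the identity component of the group of real points of a connected
reductive algebraic group $G_{\BB C}$. Let $\sigma$ be an algebraic involution of
$G_{\BB C}$ preserving $G$, and let $\theta$ be a Cartan involution commuting
with $\sigma$. We write $K=G^\theta$ and
$\mf g=\mf k\oplus\mf p=\mf h\oplus\mf q$ for the eigenspace decompositions.
In Sections 2 and 3, $H$ is the identity component of $G^\sigma$;
disconnected groups are treated in Section 4.
Let $o$ be the base point of $X=G/H$.
Haar measures on compact groups have total mass one, and Hermitian forms are
linear in the first variable.

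Following \cite{FJ}, put
$$
\mf k^d=(\mf k\cap\mf h)+i(\mf p\cap\mf h),\qquad
\mf h^d=(\mf k\cap\mf h)+i(\mf k\cap\mf q),\qquad
\mf g^d=\mf k^d+i(\mf k\cap\mf q)+(\mf p\cap\mf q).
$$
Let $K^d$, $H^d$, $G^d$ be the corresponding connected subgroups of $G_{\BB C}$.
The space $X^d=G^d/K^d$ is the {\em Riemannian form} of $X$, and its base point
is also denoted by $o$. The involution $\tau=\sigma\theta$ acts on $G^d$ and
$X^d$ and fixes the points $\exp Y\cdot o$, $Y\in\mf p\cap\mf q$.
On $\mf g^d$ it coincides with the complex conjugation relative to $\mf g$.

Fix a symmetric bilinear form $(\:,\:)$ on $\mf g$ that is invariant under
$G$, $\sigma$, $\theta$, positive on $\mf p$ and negative on $\mf k$.
It defines metrics and volume elements on $X$, $X^d$ and on the orbits
$X_c=K\cdot o\subset X$, $X^d_c=H^d\cdot o\subset X^d$.
Its Casimir element acts on $X$ and $X^d$ as the Laplace-Beltrami operator
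$\square$. The map $(g,Y)\mapsto g\exp Y\cdot o$ gives analytic diffeomorphisms
$$
K\times_{K\cap H}(\mf p\cap\mf q)\simeq X,\qquad
H^d\times_{K\cap H}(\mf p\cap\mf q)\simeq X^d.
$$
In both cases the volume element is
\begin{equation} \label{polar}
dx=J(Y)\,dY\,dx_c,\qquad
J(Y)=\det\bigl(\cosh\ad Y|_{\mf k\cap\mf q}\bigr)\cdot
\det\Bigl(\frac{\sinh\ad Y}{\ad Y}\Big|_{\mf p\cap\mf q}\Bigr),
\end{equation}
where $dx_c$ is the volume element of $X_c$ or $X^d_c$.

We call analytic functions on $X$ and $X^d$ {\em dual} if they have the same
holomorphic extension near $o$ in the common complexification.
Duality respects products, the action of $\mf g_{\BB C}$ and the operator
$\square$.

\begin{lem}[Flensted-Jensen] \label{duality}
Let $V$ be a $(\mf g,K)$-module and $v\mapsto f^d_v$ a $\mf g_{\BB C}$-map from
$V$ to analytic functions on $X^d$. Then
$$
f_v(k\exp Y\cdot o)=f^d_{k^{-1}v}(\exp Y\cdot o),
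\qquad k\in K,\quad Y\in\mf p\cap\mf q,
$$
defines a $(\mf g,K)$-map from $V$ to analytic functions on $X$,
and $f_v$ is dual to $f^d_v$.
\end{lem}

\pf
The action of $K$ on $V$ extends to $K_{\BB C}\supset H^d$. Since $H^d$ is
connected, $f^d_{hv}(x)=f^d_v(h^{-1}x)$ for $h\in H^d$.
Taking $h\in K\cap H$, we see that $f_v$ is well defined and analytic.
In the coordinates $\exp Y'\exp Y\cdot o$, with
$Y'\in(\mf k\cap\mf q)_{\BB C}$ and $Y\in(\mf p\cap\mf q)_{\BB C}$ small,
both $f_v$ and $f^d_v$ are restrictions of $f^d_{\exp(-Y')v}(\exp Y\cdot o)$.
Hence they are dual, and the $\mf g$-equivariance follows.
\qed

\subsection{The Poisson Kernel and the Discrete Series}

By \cite{FJ,OM}, the discrete part $L^2_d(X)$ of $L^2(X)$ is non-zero if and only
if some subspace $\mf t\subset\mf k\cap\mf q$ is maximal abelian in $\mf q$.
We assume this and fix $\mf t$. Let $L$ be the centralizer of $\mf t$ in $G$.
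Then $\mf l=\mf t\oplus(\mf l\cap\mf h)$ and $K\cap L$ is connected.
Linear forms on $\mf t$ are extended by zero on $\mf l\cap\mf h$.

Let $\Sigma$ and $\Sigma_c$ be the sets of roots of $i\mf t$ in $\mf g_{\BB C}$
and $\mf k_{\BB C}$, with multiplicities $m_\alpha$ and $m^c_\alpha$.
Fix a positive system $\Sigma_c^+$. A $\Sigma$-regular and
$\Sigma_c^+$-dominant $\lambda\in(i\mf t)^*$ determines
$\Sigma^+=\{\alpha\in\Sigma;\:(\lambda,\alpha)>0\}$ and
$$
\rho=\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\alpha,\qquad
\rho_c=\frac12\sum_{\alpha\in\Sigma_c^+}m^c_\alpha\alpha,\qquad
\mu=\lambda+\rho-2\rho_c.
$$
We denote by $\cL$ the set of those $\lambda$ for which $\mu$ is the differential
of a character $e^\mu$ of $K\cap L$ that is trivial on $K\cap L\cap H$.
We do not require $\mu$ to be dominant.

Let $\mf u\subset\mf g_{\BB C}$ be the sum of the positive root spaces and
$\mf r=\mf l_{\BB C}\oplus\mf u$. With $A^d=\exp(i\mf t)$ and
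$N^d=\exp(\mf u\cap\mf g^d)$ we have an Iwasawa decomposition $G^d=N^dA^dK^d$.
Put $\bar N^d=\tau(N^d)$ and $\bar N_c=\bar N^d\cap H^d$. We give these two groups
the Haar measures of the Riemannian manifolds $\bar N^d\cdot o$ and
$\bar N_c\cdot o$. The {\em Poisson kernel} and the $c$-function are
\begin{equation} \label{C-def}
e_\lambda(na\cdot o)=a^{\lambda+\rho}\quad(n\in N^d,\ a\in A^d),\qquad
C(\lambda)=\int_{\bar N^d}e_\lambda(\bar n\cdot o)\,d\bar n.
\end{equation}
The integral converges and equals (\ref{C-formula}); see the Appendix.
Let $C_c$ be the $c$-function of $X^d_c$. Since $\lambda+\rho=\mu+2\rho_c$,
for dominant $\mu$ we have
\begin{equation} \label{Cc-def}
\int_{\bar N_c}e_\lambda(\bar n\cdot o)\,d\bar n=C_c(\mu+\rho_c).
\end{equation}

For fixed $x\in X^d$, the function $g\mapsto e_\lambda(g^{-1}x)$ is a section of a
line bundle on the flag manifold of $G^d$. Consider the hyperfunctions supported
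on the $(K\cap H)$-orbit of the base point, which is a closed $H^d$-orbit.
Let $V_\lambda$ be the space of $K$-finite functions on $X$ whose duals are
obtained by applying such a hyperfunction to this section.

\begin{thm}[Oshima-Matsuki \cite{OM}, Vogan \cite{V2}] \label{OMV}
For $\lambda\in\cL$, the $(\mf g,K)$-module $V_\lambda$ lies in $L^2(X)$.
It is irreducible or zero, and it is isomorphic to the derived functor module
$\cA_\lambda$ defined below. The sum of the $V_\lambda$, $\lambda\in\cL$, is dense
in $L^2_d(X)$.
\end{thm}

\subsection{The Poisson Transform and the Invariant Pairing} \label{modules}

In this subsection we use the de Rham model of Zuckerman's functor
(cf.\ \cite{DV}), in which both the Poisson transform and the Hermitian form are
integrals over compact groups. For $\lambda\in\cL$ let
$$
\cM_\lambda={\cal U}(\mf g_{\BB C})\otimes_{{\cal U}(\mf r)}\BB C_{-\lambda-\rho},
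$$
with generator ${\bf 1}$. It is a $(\mf g,K\cap L)$-module, where $K\cap L$ acts on
${\bf 1}$ by $e^{-\mu}\cdot\det(\Ad|_{\mf u\cap\mf k_{\BB C}})^{-1}$.
It has a unique $\mf g$-invariant Hermitian form with
$\langle{\bf 1},{\bf 1}\rangle=1$, the Shapovalov form.
Under left translations, $e_\lambda$ is an eigenvector of $\mf r$ of weight
$-\lambda-\rho$. So there is a $\mf g_{\BB C}$-map $m\mapsto m\cdot e_\lambda$ from
$\cM_\lambda$ to functions on $X^d$ that sends ${\bf 1}$ to $e_\lambda$.

Consider the left $K$-finite differential forms $\phi$ on $K$ with values in
finite-dimensional subspaces of $\cM_\lambda$. We keep those that are annihilated
by contraction with $\mf k\cap\mf l$ and satisfy $R_l^*\phi=l^{-1}\phi$ for
$l\in K\cap L$, where $R_l$ is the right translation.
They form a complex with differential
$$
\nabla\phi=d\phi+(k^{-1}dk)\wedge\phi.
$$
The group $K$ acts by left translations, and $Y\in\mf g$ acts by
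$(Y\phi)(k)=(\Ad(k^{-1})Y)\phi(k)$. Both actions commute with $\nabla$.
Let $s=\dim(\mf u\cap\mf k_{\BB C})$, which is the complex dimension of
$K/(K\cap L)$. The cohomology in degree $s$ is the $(\mf g,K)$-module
$\cA_\lambda$.

Fix a non-zero left-invariant complex $s$-form $\Omega$ on $K$ that is annihilated
by contraction with $\mf r\cap\mf k_{\BB C}$. We use the same $\Omega$ for all
$\lambda$. For two $s$-forms $\phi$, $\phi'$, the Shapovalov form gives a scalar
$2s$-form $\langle\phi\wedge\phi'\rangle$, which is a function times
$\Omega\wedge\bar\Omega$. Define
\begin{equation} \label{B-def}
B(\phi,\phi')=\int_K\frac{\langle\phi\wedge\phi'\rangle}{\Omega\wedge\bar\Omega}\,dk.
\end{equation}
The Shapovalov form is $\mf g$-invariant. By Stokes' theorem on $K/(K\cap L)$,
$B$ therefore descends to an invariant Hermitian form on $\cA_\lambda$.
This is the form of Enright-Wallach \cite{EW} and Vogan \cite{V1}.

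By the Iwasawa decomposition of $\mf h^d$, the complexification of
$(\mf k\cap\mf h)/(\mf k\cap\mf h\cap\mf l)$ is
$\mf k_{\BB C}/(\mf r\cap\mf k_{\BB C})$. Hence we can choose
$\Xi\in\bigwedge^s(\mf k\cap\mf h)_{\BB C}$ with $\Omega(\Xi)=1$. Define
\begin{equation} \label{P-def}
(\cP^d_\lambda\phi)(x)=\int_{K\cap H}
\bigl(\phi(k)(\Xi)\cdot e_\lambda\bigr)(k^{-1}x)\,dk,\qquad x\in X^d.
\end{equation}

\begin{lem}
The map $\cP^d_\lambda$ commutes with $\mf g_{\BB C}$ and annihilates exact forms.
Through Lemma \ref{duality} it defines a $(\mf g,K)$-map
$\cP_\lambda:\cA_\lambda\to V_\lambda$.
\end{lem}

\pf
The equivariance is immediate from the definition of the $\mf g$-action.
Let $\phi=\nabla\phi_1$ and fix $x$. The scalar form
$(\phi_1(k)\cdot e_\lambda)(k^{-1}x)$ on $K\cap H$ descends to the compact oriented
$s$-manifold $(K\cap H)/(K\cap H\cap L)_0$. Its differential is
$(\phi(k)\cdot e_\lambda)(k^{-1}x)$, so (\ref{P-def}) vanishes by Stokes' theorem.
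Finally, for $u\in{\cal U}(\mf g_{\BB C})$, the value $(ue_\lambda)(k^{-1}x)$ is the
right derivative by $u$ of $g\mapsto e_\lambda(g^{-1}x)$ at $g=k$.
Thus (\ref{P-def}) applies a distribution supported on the closed orbit to the
Poisson kernel.
\qed

\section{The Discrete Series Component}

\subsection{Norms of the Flensted-Jensen Functions}

In this subsection we assume that $\lambda\in\cL$ and that $\mu$ is
$\Sigma_c^+$-dominant. Let $E$ be the irreducible unitary $K$-module with a unit
vector $v_\mu$ that is annihilated by $\mf u\cap\mf k_{\BB C}$ and transforms by
$e^\mu$ under $K\cap L$. For $v\in E$ put
\begin{equation} \label{phi-v}
\phi_v(k)=\langle kv_\mu,v\rangle\,\Omega\otimes{\bf 1}.
\end{equation}
Since $R_l^*\Omega=\det(\Ad(l)|_{\mf u\cap\mf k_{\BB C}})\,\Omega$, this form belongs
to our complex. It is horizontal and equivariant for all of
$\mf r\cap\mf k_{\BB C}$. By Cartan's formula, $\nabla\phi_v$ is then horizontal for
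this subalgebra of codimension $s$. As it has degree $s+1$, it vanishes.
The function $f_v=\cP_\lambda\phi_v$ is given by
$$
f_v(k\exp Y\cdot o)=\bigl\langle k\Psi(\exp Y\cdot o),v\bigr\rangle,\qquad
\Psi(x)=\int_{K\cap H}e_\lambda(k^{-1}x)\,kv_\mu\,dk.
$$
We will see that $\Psi(o)\ne0$. For $v=\Psi(o)/|\Psi(o)|^2$ the dual of $f_v$ is
$\int_{K\cap H}e_\lambda(k^{-1}x)\,dk$. This $f_v$ is Flensted-Jensen's function
$\psi_\lambda$, normalized by $\psi_\lambda(o)=1$. Throughout this section we write
$$
b=\vol(X_c)/C_c(\rho_c).
$$

\begin{thm} \label{FJ-norm}
For every $v\in E$,
$$
\int_X|f_v|^2\,dx=\frac{C(\lambda)}{C_c(\mu+\rho_c)}\int_{X_c}|f_v|^2\,dx_c
=b\,C(\lambda)\,B(\phi_v,\phi_v).
$$
In particular,
$$
\int_X|\psi_\lambda|^2\,dx=\frac{\vol(X_c)}{\dim E}\cdot
\frac{C(\lambda)}{C_c(\mu+\rho_c)}.
$$
\end{thm}

\pf
Since $\mu-\lambda-\rho=-2\rho_c$, we may apply (\ref{density}) to the function
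$h\mapsto e_\lambda(h^{-1}x)\,hv_\mu$ on $H^d$.
For $\bar n\in\bar N_c$ we have $\langle\bar nv_\mu,v_\mu\rangle=1$, and so
\begin{equation} \label{Psi-top}
\langle\Psi(x),v_\mu\rangle
=\frac1{C_c(\rho_c)}\int_{\bar N_c}e_\lambda(\bar nx)\,d\bar n>0.
\end{equation}
The vector $\Psi(o)$ is the orthogonal projection of $v_\mu$ onto $E^{K\cap H}$.
Hence, by (\ref{Cc-def}),
\begin{equation} \label{Psi-o}
|\Psi(o)|^2=C_c(\mu+\rho_c)/C_c(\rho_c).
\end{equation}

Let $y=\exp Y\cdot o$ with $Y\in\mf p\cap\mf q$. The function $\Psi$ is
$(K\cap H)$-equivariant, so
$$
|\Psi(y)|^2=\int_{K\cap H}e_\lambda(k^{-1}y)\,\langle\Psi(k^{-1}y),v_\mu\rangle\,dk.
$$
We integrate this against the $(K\cap H)$-invariant measure $J(Y)\,dY$ and
substitute (\ref{Psi-top}). All the integrands are positive.
Since $\tau y=y$ and $\tau(\bar n)\in N^d$, we have
$e_\lambda(y)=e_\lambda(\tau(\bar ny))$. Therefore
\begin{equation} \label{unfold}
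C_c(\rho_c)\int_{\mf p\cap\mf q}|\Psi(y)|^2J(Y)\,dY
=\int_{\bar N_c}\int_{\mf p\cap\mf q}\Theta(\bar n\exp Y\cdot o)\,J(Y)\,dY\,d\bar n,
\end{equation}
where $\Theta(x)=e_\lambda(x)\,e_\lambda(\tau x)$.

The function $\Theta$ is $A^d$-invariant, because $\tau(a)=a^{-1}$ for $a\in A^d$.
The group $A^d\bar N_c$ acts simply transitively on $X^d_c$. By (\ref{polar}),
$x=a\bar n\exp Y\cdot o$ are global coordinates on $X^d$, in which
$dx=da\,d\bar n\,J(Y)\,dY$. Thus the right hand side of (\ref{unfold}) is the
integral of $\Theta$ over $A^d\backslash X^d$ against the quotient measure
$dx/da$. We can compute the same integral in the coordinates $x=a\bar n\cdot o$,
$\bar n\in\bar N^d$, in which $dx=da\,d\bar n$.
Since $\Theta(\bar n\cdot o)=e_\lambda(\bar n\cdot o)$, the result is the integral
(\ref{C-def}). We have proved
\begin{equation} \label{Psi-norm}
\int_{\mf p\cap\mf q}|\Psi(\exp Y\cdot o)|^2J(Y)\,dY=C(\lambda)/C_c(\rho_c).
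\end{equation}

By Schur orthogonality, $B(\phi_v,\phi_v)=|v|^2/\dim E$. For the same reason the
integrals of $|f_v|^2$ over $X$ and $X_c$ equal $\vol(X_c)|v|^2/\dim E$ multiplied
by (\ref{Psi-norm}) and (\ref{Psi-o}) respectively. The theorem follows.
\qed

\begin{rem}
This proof does not use Theorem \ref{OMV}. It therefore gives a short proof that
$\psi_\lambda$ is square integrable, which was shown in \cite{FJ} for sufficiently
regular $\lambda$ and in \cite{OM} in general.
\end{rem}

\subsection{The Discrete Series Projector}

We now drop the assumption on $\mu$ and state the main result of this section.

\begin{thm} \label{isometry}
For every $\lambda\in\cL$ and all $\phi,\phi'\in\cA_\lambda$,
\begin{equation} \label{isometry-eq}
\int_X\cP_\lambda\phi\cdot\overline{\cP_\lambda\phi'}\,dx=b\,C(\lambda)\,B(\phi,\phi').
\end{equation}
The form $B$ is positive definite, $\cP_\lambda$ maps $\cA_\lambda$ isomorphically
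onto $V_\lambda$, and the spaces $V_\lambda$ are mutually orthogonal.
Consequently, the orthogonal projector of $L^2(X)$ onto $L^2_d(X)$ is
$$
\sum_{\lambda\in\cL}\frac1{b\,C(\lambda)}\,\cP_\lambda\cP_\lambda^*,
$$
where $\cP_\lambda$ is extended to the completion of $\cA_\lambda$ with respect to $B$.
\end{thm}

We prove this in Subsection \ref{isometry-proof}, after studying translation of
the parameter.

\subsection{Translation of the Parameter} \label{translation}

Fix $\lambda\in\cL$ and a positive integer $n$, and put $\omega=4n\rho$.
By the Cartan-Helgason theorem, the adjoint group of $\mf g_{\BB C}$ has an
irreducible finite-dimensional module $F$ with highest weight $\omega$ and an
$\mf h_{\BB C}$-fixed vector $v_0$.
Let $F_\varpi$ be its weight spaces for $i\mf t$. The space $F_\omega$ is an
$\mf r$-stable line, spanned by the component $v_\omega$ of $v_0$.
We have $\lambda+\omega\in\cL$, with the same $\Sigma^+$.

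Since $\omega$ is imaginary on $\mf l$, the module $F$ has a $G$-invariant
Hermitian form with $\langle v_\omega,v_\omega\rangle=1$. It is usually indefinite.
The spaces $F_\varpi$ are mutually orthogonal, and
\begin{equation} \label{tau-inv}
\langle gv,\tau(g)v'\rangle=\langle v,v'\rangle,\qquad g\in G^d.
\end{equation}
The formula $\bfv(g\cdot o)=gv_0$ defines dual $F$-valued functions on $X$ and $X^d$.
We apply $\square$ to $F$-valued functions componentwise.

Put $\kappa_\varpi=|\lambda+\varpi|^2-|\rho|^2$ and $\kappa=\kappa_\omega$.
A weight $\varpi\ne\omega$ of $F$ satisfies $|\varpi|\le|\omega|$ and
$(\lambda,\varpi)<(\lambda,\omega)$, so $\kappa_\varpi<\kappa$. Define
$$
Q_\lambda(t)=\prod_{\varpi\ne\omega}
\Bigl(\frac{t-\kappa_\varpi}{\kappa-\kappa_\varpi}\Bigr)^{\dim F_\varpi}.
$$

\begin{lem} \label{kernel-shift}
On $X^d$ we have
$$
e_\lambda(x)=\bigl\langle e_{\lambda+\omega}(x)v_\omega,\bfv(\tau x)\bigr\rangle,
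\qquad
Q_\lambda(\square)(e_\lambda\bfv)
=\frac{C(\lambda)}{C(\lambda+\omega)}\,e_{\lambda+\omega}\,v_\omega.
$$
\end{lem}

\pf
Let $x=g\cdot o$ with $g\in N^da$, $a\in A^d$. By (\ref{tau-inv}),
$\langle v_\omega,\bfv(\tau x)\rangle=\langle g^{-1}v_\omega,v_0\rangle=a^{-\omega}$.
This is the first identity.

Identify $X^d$ with the group $N^dA^d$. Then $\square$ is the right action of an
element $D$ of its enveloping algebra. This element is the sum of
$\sum_jY_j^2-2Y_\rho$ and a sum of squares of elements of $\mf n^d$.
Here $Y_j$ is an orthonormal basis of $i\mf t$ and $Y_\rho$ is dual to $\rho$.
Let $\pi$ be the representation of $N^dA^d$ on $F$ twisted by $a^{\lambda+\rho}$.
Then $(e_\lambda\bfv)(g)=\pi(g)v_0$, and so
$$
Q_\lambda(\square)(e_\lambda\bfv)(g)=\pi(g)\,Q_\lambda(\pi(D))\,v_0.
$$
The operator $\pi(D)$ acts on $F_\varpi$ by $\kappa_\varpi$, up to terms of higher
weight. Hence $\kappa$ is a simple eigenvalue with eigenvector $v_\omega$, and by
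the Cayley-Hamilton theorem $Q_\lambda(\pi(D))v_0=\gamma v_\omega$ for some scalar
$\gamma$. Thus $Q_\lambda(\square)(e_\lambda\bfv)=\gamma\,e_{\lambda+\omega}v_\omega$.

To find $\gamma$, we pair this identity with $v_0$ and average over $K^d$.
The function $\langle\bfv,v_0\rangle$ is $K^d$-invariant. In terms of the spherical
functions $\Phi_\lambda$ of the Appendix we get
$$
Q_\lambda(\square)\,U=\gamma\,\Phi_{\lambda+\omega},\qquad
U=\langle\bfv,v_0\rangle\,\Phi_\lambda.
$$
Take a strictly dominant $Y\in i\mf t$ and let $t\to+\infty$. By (\ref{asymptotics}),
$$
e^{-t(\lambda+\omega-\rho)(Y)}\,U(a\exp(tY)\cdot o)\longrightarrow
\frac{C(\lambda)}{C(\rho)}\,a^{\lambda+\omega-\rho}
$$
locally uniformly in $a\in A^d$. The same holds for $\Phi_{\lambda+\omega}$ with
$C(\lambda+\omega)$ in place of $C(\lambda)$.
The radial part of $\square$ is
$\sum_jY_j^2+\sum_{\alpha\in\Sigma^+}m_\alpha\coth\alpha\cdot Y_\alpha$.
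Its translates by $tY$ converge, with all derivatives of the coefficients, to
$\sum_jY_j^2+2Y_\rho$. This operator multiplies $a^{\lambda+\omega-\rho}$ by $\kappa$.
Passing to the limit in the sense of distributions and using $Q_\lambda(\kappa)=1$,
we obtain $C(\lambda)=\gamma\,C(\lambda+\omega)$.
\qed

\begin{prop} \label{shift}
There is a $(\mf g,K)$-map $\phi\mapsto\hat\phi$ from $\cA_\lambda$ to
$F\otimes\cA_{\lambda+\omega}$ that preserves the Hermitian forms and has the
following property. If $f=\cP_\lambda\phi$ and
$\bff=(1\otimes\cP_{\lambda+\omega})\hat\phi$, then on $X$
\begin{equation} \label{shift-eq}
f=\langle\bff,\bfv\rangle,\qquad
Q_\lambda(\square)(f\bfv)=\frac{C(\lambda)}{C(\lambda+\omega)}\,\bff,\qquad
\square\,\bff=\kappa\,\bff.
\end{equation}
\end{prop}

\pf
There is a $(\mf g,K\cap L)$-map $\iota:\cM_\lambda\to F\otimes\cM_{\lambda+\omega}$
with $\iota({\bf 1})=v_\omega\otimes{\bf 1}$. It preserves the Hermitian forms, by
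the uniqueness of the Shapovalov form. Put
$\hat\phi(k)=(k\otimes1)\,\iota\phi(k)$. By the Leibniz rule this is a map of
complexes, and it commutes with $\mf g$ and $K$. It preserves the integrand of
(\ref{B-def}), because $K$ preserves the form on $F$.

Let $G^d$ act on $F$-valued functions on $X^d$ by $(gU)(x)=gU(g^{-1}x)$.
If a scalar or $F$-valued function $U$ is an eigenvector of $\mf r$ of weight
$-\lambda-\rho$, set
$$
T_\phi U=\int_{K\cap H}k\bigl(\phi(k)(\Xi)\cdot U\bigr)\,dk.
$$
The duals of $f$ and $\bff$ are $T_\phi e_\lambda$ and
$T_\phi(e_{\lambda+\omega}v_\omega)$.
Multiplication by $\bfv$, the operator $\square$ and the map
$U\mapsto\langle U,\bfv\circ\tau\rangle$ are linear and $G^d$-equivariant,
so they commute with $T_\phi$. Apply $T_\phi$ to the identities of Lemma
\ref{kernel-shift} and to
$\square(e_{\lambda+\omega}v_\omega)=\kappa\,e_{\lambda+\omega}v_\omega$.
By duality we get the last two identities in (\ref{shift-eq}).
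We get the first one at the points $\exp Y\cdot o$, which are fixed by $\tau$,
and then everywhere on $X$ by $K$-equivariance.
\qed

The components of $f\bfv$ need not be square integrable, so we cannot apply
Green's formula to them one at a time. The next proposition shows that it does
apply after contraction with the invariant form on $F$.

\begin{prop} \label{green}
Let $f$, $\bff$ be as in Proposition \ref{shift}, and let $f'\in V_{\lambda'}$ for
some $\lambda'\in\cL$. If $Q$ is a real polynomial with $Q(\kappa)=1$, then
$$
\int_Xf\,\overline{f'}\,dx=\int_X\bigl\langle\bff,Q(\square)(f'\bfv)\bigr\rangle\,dx,
$$
and both integrals converge absolutely.
\end{prop}

\pf
For $U:X\to F$ put $\tilde U(g)=g^{-1}U(g\cdot o)$, and let $R$ denote right
differentiation on $G$. We call $U$ {\em tame} if, for each
$u\in{\cal U}(\mf g_{\BB C})$, there is an $h\in L^2(X)$ such that
$$
\|R(u)\tilde U(k\exp Y)\|\le h(k\exp Y\cdot o),
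\qquad k\in K,\quad Y\in\mf p\cap\mf q.
$$
Here $\|\cdot\|$ is any norm on $F$.

First we show that $f'\bfv$ is tame. In this case $\tilde U(g)=f'(g\cdot o)v_0$.
Let $\mf a_q$ be maximal abelian in $\mf p\cap\mf q$. After conjugating by the
compact group $K\cap H$, we may assume that $Y$ lies in one of the finitely many
closed chambers for the roots of $\mf a_q$ in $\mf g$.
Let $\mf s$ be the sum of the weight spaces of $\mf a_q$ whose weights are
non-positive on this chamber. It is a subalgebra, and $\mf g=\mf s+\mf h$ because
$\sigma$ changes the signs of the weights. By the Poincar\'e-Birkhoff-Witt theorem
and the right $H$-invariance of $f'$, we may assume that
$u\in{\cal U}(\mf s_{\BB C})$. Then $\Ad(k\exp Y)u$ stays in a bounded subset of a
finite-dimensional space. Hence $|R(u)f'|$ is bounded at $k\exp Y$ by a fixed finite
sum of absolute values of left derivatives of $f'$. These derivatives lie in
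$V_{\lambda'}\subset L^2(X)$.

Under $U\mapsto\tilde U$, right differentiation by $Y'\in\mf g$ becomes $R(Y')$
plus the action of $Y'$ on $F$. Therefore $\square$ preserves tameness.
By (\ref{shift-eq}), $\bff$ is tame. Write $1-Q(t)=(t-\kappa)S(t)$ and let
$\bfw=S(\square)(f'\bfv)$, which is tame as well. From (\ref{shift-eq}) we obtain
\begin{equation} \label{divergence}
f\,\overline{f'}-\bigl\langle\bff,Q(\square)(f'\bfv)\bigr\rangle
=\langle\bff,\square\bfw\rangle-\langle\square\bff,\bfw\rangle.
\end{equation}
The form on $F$ is $G$-invariant, so
$\langle U,U'\rangle=\langle\tilde U,\tilde U'\rangle$.
Hence every term of (\ref{divergence}) is integrable.

Let $r(k\exp Y\cdot o)=|Y|$. By Gauss' lemma, the gradient $\partial_r$ of $r$ is
right differentiation by $Y/|Y|$ at $k\exp Y$. It follows that
$\langle\bff,\partial_r\bfw\rangle$ and $\langle\partial_r\bff,\bfw\rangle$ are also
integrable. Choose a smooth function $h_0$ on $\BB R$ that equals $1$ on
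$(-\infty,0]$ and $0$ on $[1,\infty)$. For $t>0$, Green's formula shows that the
integral of (\ref{divergence}) against $h_0(r-t)$ is
$$
-\int_Xh_0'(r-t)\bigl(\langle\bff,\partial_r\bfw\rangle
-\langle\partial_r\bff,\bfw\rangle\bigr)\,dx.
$$
This tends to zero as $t\to\infty$.
\qed

\subsection{Proof of Theorem \ref{isometry}} \label{isometry-proof}

\pf
Suppose first that $\lambda$ is far from the walls. Then $\mu$ is dominant and
$\cA_\lambda$ is irreducible, by Proposition \ref{Aq-facts}(b).
Both sides of (\ref{isometry-eq}) are invariant Hermitian forms on $\cA_\lambda$.
By Theorem \ref{FJ-norm} they take the same non-zero value on $\phi_v$, $v\ne0$.
Hence they are equal.

For arbitrary $\lambda\in\cL$, choose $n$ so large that $\lambda+\omega$ is far from
the walls. Let $f$, $\bff$ and $f'$, $\bff'$ correspond to $\phi$ and $\phi'$.
We apply Proposition \ref{green} with $Q=Q_\lambda$, then (\ref{shift-eq}), and then
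the case already proved:
$$
\int_Xf\,\overline{f'}\,dx
=\frac{C(\lambda)}{C(\lambda+\omega)}\int_X\langle\bff,\bff'\rangle\,dx
=b\,C(\lambda)\,B(\hat\phi,\hat\phi')=b\,C(\lambda)\,B(\phi,\phi').
$$
This proves (\ref{isometry-eq}). By Proposition \ref{Aq-facts}(a), $B$ is
nondegenerate. So it is positive definite and $\cP_\lambda$ is injective.
By Theorem \ref{OMV} the image of $\cP_\lambda$ is all of $V_\lambda$.

Now let $f\in V_\lambda$ and $f'\in V_{\lambda'}$ with $\lambda'\ne\lambda$.
We mark the objects attached to $\lambda'$ by primes. The weights $\omega=4n\rho$ and
$\omega'=4n\rho'$ are conjugate under the Weyl group of $\Sigma$, so we may use the
same $F$ and $\bfv$ for both. For large $n$ we have $\mu+\omega\ne\mu'+\omega'$.
Then $V_{\lambda+\omega}$ and $V_{\lambda'+\omega'}$ are inequivalent, by Proposition
\ref{Aq-facts}(b), and hence orthogonal. By symmetry we may assume
$\kappa\ge\kappa'$.
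If $\kappa=\kappa'$, take $Q=Q_{\lambda'}$. Then the components of
$Q(\square)(f'\bfv)$ lie in $V_{\lambda'+\omega'}$, while those of $\bff$ lie in
$V_{\lambda+\omega}$.
If $\kappa>\kappa'$, the polynomial $(t-\kappa')Q_{\lambda'}(t)$ does not vanish at
$\kappa$, and we take $Q$ to be its multiple with $Q(\kappa)=1$.
Then $Q(\square)(f'\bfv)=0$.
In both cases Proposition \ref{green} shows that $f$ is orthogonal to $f'$.
The formula for the projector now follows from Theorem \ref{OMV}.
\qed

\section{Separation of the Series and the Plancherel Measure of $G/H$}

\subsection{The Fourier Transforms}

In this section $G$ is semisimple and $H$ is any open subgroup of $G^\sigma$.
Fix a maximal abelian subspace $\mf a_q\subset\mf p\cap\mf q$, and let $P$ be a
$\sigma\theta$-stable parabolic subgroup containing $\exp\mf a_q$. We allow $P=G$.
Write $P=MAN$, where $MA=P\cap\theta P$, the space $\mf a$ is the part of the center
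of $\mf m\oplus\mf a$ lying in $\mf p\cap\mf q$, and $\mf m\perp\mf a$.
The group $M/M_0$ is finite and abelian.

The open $P$-orbits on $X$ are the sets $Pw\cdot o$, where $w$ runs over a finite
subset of the normalizer of $\mf a_q$ in $K$. Each $X_w=Mw\cdot o$ is a symmetric
space of $M$. Let $f\in{\cal C}^\infty_c(X)$ be $K$-finite, and let $k\in K$.
The Fourier transform $\hat f_w(\nu,k)\in L^2_d(X_w)$ is defined by its inner
products with $(K\cap M)$-finite vectors $h\in L^2_d(X_w)$:
\begin{equation} \label{fourier}
\bigl\langle\hat f_w(\nu,k),h\bigr\rangle=\int_N\int_A\int_{X_w}
f(knay)\,a^{\nu-\rho_P}\,\overline{h(y)}\,dy\,da\,dn.
\end{equation}
Here $\nu\in\mf a^*_{\BB C}$, and $\rho_P$ is half the trace of $\mf a$ on $\mf n$.
The integral converges when $-\operatorname{Re}\nu$ is sufficiently dominant, and it
is continued meromorphically in $\nu$ \cite{CD}.

Let $\xi$ be an irreducible admissible representation of $M$. The composition of the
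standard intertwining operators
$\Ind_P^G(\xi\otimes e^\nu)\to\Ind_{\theta P}^G(\xi\otimes e^\nu)
\to\Ind_P^G(\xi\otimes e^\nu)$ is a meromorphic scalar $\eta(\xi,\nu)$.
It is non-negative for unitary $\xi$ and imaginary $\nu$.
We use the Plancherel theorem in its unnormalized form; see \cite[Section 10]{B}.

\begin{thm}[Delorme \cite{D}, van den Ban-Schlichtkrull \cite{BS}] \label{DBS}
There are mutually orthogonal $G$-invariant projectors $\Pi_P$ in $L^2(X)$, one for
each class of associated parabolic subgroups $P$, with $\sum_P\Pi_P=1$ and
$$
\|\Pi_Pf\|^2=\sum_wc_{P,w}\sum_\xi\int_{i\mf a^*}\int_K
\|\hat f_w(\nu,k)_\xi\|^2\,dk\,\frac{d\nu}{\eta(\xi,\nu)}.
$$
Here $\xi$ runs over the discrete series of $X_w$, and the subscript $\xi$ denotes
the isotypic component. The constants $c_{P,w}>0$ depend only on $P$, $w$ and the
normalization of measures.
\end{thm}

\subsection{The Parameters of a Series} \label{parameters}

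In this subsection we fix $P$ and $w$ with $L^2_d(X_w)\ne0$. Replacing $\sigma$, $H$,
$o$ by their translates under $w$, we assume $w=1$. We apply the notation of
Sections 2 and 3 to the group $M_0$. Thus $\mf t\subset\mf m\cap\mf k\cap\mf q$,
the group $L$ is the centralizer of $\mf t$ in $M_0$, and
$\cL$, $\cA_\lambda$, $C(\lambda)$ refer to $M_0/(M\cap H)_0$.

Let $\mf a_{\mf l}$ be maximal abelian in $\mf l\cap\mf p$, and let $\mf j_k$ be a
Cartan subalgebra of the centralizer of $\mf a_{\mf l}$ in $\mf l\cap\mf k$.
Put $\mf j_p=\mf a_{\mf l}\oplus\mf a$. Then $\mf j=\mf j_k\oplus\mf j_p$ is a Cartan
subalgebra of $\mf g$ containing $\mf t$. Choose positive roots of $\mf j$ in
$\mf l_{\BB C}$ compatible with an ordering of the roots of $\mf a_{\mf l}$, and let
$\rho_{\mf l}$ be their half-sum. Let $\Delta(\mf n)$ be the set of roots of $\mf j$ in
$\mf n_{\BB C}$. We extend $\lambda$ by zero on $\mf a$, and $\nu$ by zero on $\mf m$.

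A root $\beta$ of $\mf j$ is {\em real} if it vanishes on $\mf j_k$. For real $\beta$ put
\begin{equation} \label{z-beta}
z_\beta=\exp(\pi i\beta^\vee)\in K\cap M,\qquad
n_\beta=\frac12\sum_{\beta'}\langle\beta',\beta^\vee\rangle\in\BB Z,
\end{equation}
where $\beta'$ runs over the roots whose restriction to $\mf j_p$ is a positive
multiple of $\beta$. The elements $z_\beta$ generate a finite abelian group $Z$ that
centralizes $\mf j$. Let
$$
M'=ZM_0,\qquad K'=K\cap M',\qquad L'=Z(K\cap L).
$$
Then $L'$ is the centralizer of $\mf t$ in $K'$, and $L'/(K\cap L)\simeq M'/M_0$.

Let $\lambda\in\cL$, and let $\chi$ be a character of $L'$ that extends $e^{-\mu}$.
Define $\epsilon_\beta\in\{0,1\}$ by
\begin{equation} \label{parity}
(-1)^{\epsilon_\beta}=(-1)^{n_\beta-1}\chi(z_\beta).
\end{equation}
Let $L'$ act on the generator of $\cM_\lambda$ by
$\chi\cdot\det(\Ad|_{\mf u\cap\mf k_{\BB C}})^{-1}$. The forms of Subsection
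\ref{modules} extend uniquely to $L'$-equivariant forms on $K'$. This makes
$\cA_\lambda$ an $(\mf m,K')$-module $\cA_{\lambda,\chi}$, and $B$ is $K'$-invariant.
The formula of Lemma \ref{duality}, now with $k\in K'$, defines a Poisson transform
$\cP_{\lambda,\chi}$ with values in functions on $M'/(M\cap H)_0$.
We denote by $\cL_{P,w}$ the set of pairs $(\lambda,\chi)$ such that $\chi$ is trivial
on $L'\cap H$.

\begin{lem} \label{disconnected}
For $(\lambda,\chi)\in\cL_{P,w}$ the functions $\cP_{\lambda,\chi}\phi$ descend to
$M'\cdot o$, and
$$
\int_{M'\cdot o}|\cP_{\lambda,\chi}\phi|^2\,dy=b_w\,C(\lambda)\,B(\phi,\phi),
\qquad b_w=\vol(K'\cdot o)/C_c(\rho_c).
$$
The images of these maps $\cP_{\lambda,\chi}$ are mutually orthogonal, and their sum is
dense in $L^2_d(M'\cdot o)$.
\end{lem}

\pf
Apply Theorem \ref{isometry} on each connected component of $M'/(M\cap H)_0$.
The extensions $\chi$ of $e^{-\mu}$ differ by the characters of $M'/M_0$, and so do the
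corresponding Poisson transforms. Fourier analysis on $M'/M_0$ gives the lemma for the
space $M'/(M\cap H)_0$, with all extensions $\chi$ allowed.

This space is a finite covering of $M'\cdot o$ with deck group
$(K'\cap H)/(K'\cap H)_0$. Every class in the deck group has a representative that
preserves $\mf t$ and $\Sigma_c^+$. Such an element normalizes the parabolic subalgebra
$\mf r\cap\mf k_{\BB C}$, so it lies in $L'\cap H$.
Let $l\in L'\cap H$ act on the Riemannian form by conjugation. It fixes $e_\lambda$.
Modulo $\mf k\cap\mf l$, it multiplies $\Xi$ by
$\det(\Ad(l)|_{\mf u\cap\mf k_{\BB C}})=\pm1$. This sign cancels the determinant in the
action of $l$ on ${\bf 1}$. Substituting $k\mapsto lkl^{-1}$ in (\ref{P-def}), we get
$$
\cP^d_\lambda(l\phi)(x)=\chi(l)\,(\cP^d_\lambda\phi)(l^{-1}x).
$$
Hence right translation by $l$ multiplies $\cP_{\lambda,\chi}\phi$ by $\chi(l)^{-1}$.
Taking invariants of the deck group proves the lemma.
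\qed

\subsection{The Plancherel Measure}

All the symbols in (\ref{Pl}) have now been defined.

\begin{prop} \label{eta-prop}
Let $\xi$ be an irreducible unitary representation of $M$ whose restriction to $M'$
contains a non-zero module $\cA_{\lambda,\chi}$. Then
$$
1/\eta(\xi,\nu)=c_{\mf j}\cdot C(\lambda)\cdot\Pl(\lambda,\chi,\nu),\qquad\nu\in i\mf a^*,
$$
where $c_{\mf j}>0$ is the constant in (\ref{HC-product}).
\end{prop}

We postpone the proof to the next subsection. For $(\lambda,\chi)\in\cL_{P,w}$ we extend
the functions $\cP_{\lambda,\chi}\phi$ by zero from $M'w\cdot o$ to $X_w$. Put
$$
\|\hat f_w(\lambda,\chi,\nu)\|^2=\sum_j\int_K
\bigl|\bigl\langle\hat f_w(\nu,k),\cP_{\lambda,\chi}\phi_j\bigr\rangle\bigr|^2\,dk,
$$
where $\phi_j$ is a $B$-orthonormal basis of $\cA_\lambda$. This quantity is built from
the integrals (\ref{B-def}), (\ref{P-def}) and (\ref{fourier}) alone. It involves no
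normalization by an $L^2$-norm or an intertwining operator.

\begin{thm} \label{plancherel}
For every $K$-finite $f\in{\cal C}^\infty_c(X)$ we have $f=\sum_P\Pi_Pf$ and
$$
\|\Pi_Pf\|^2=\sum_wc'_{P,w}\sum_{(\lambda,\chi)\in\cL_{P,w}}\int_{i\mf a^*}
\|\hat f_w(\lambda,\chi,\nu)\|^2\,\Pl(\lambda,\chi,\nu)\,d\nu,
$$
with the density $\Pl$ given by (\ref{Pl}) and (\ref{C-formula}).
Here $c'_{P,w}=c_{P,w}\,c_{\mf j}\,d_w/b_w$, and $d_w$ is the number of $M'$-orbits on
$X_w$. These constants do not depend on $\lambda$, $\chi$, $\nu$.
\end{thm}

\pf
The subgroup $M'$ is normal in $M$. So $X_w$ is a disjoint union of $d_w$ translates
$mM'w\cdot o$ with $m\in K\cap M$. By Lemma \ref{disconnected}, the functions
$$
\bigl(b_wC(\lambda)\bigr)^{-1/2}\,m\cdot\cP_{\lambda,\chi}\phi_j
$$
form an orthonormal basis of $L^2_d(X_w)$. If such a function has a non-zero
$\xi$-component, then $\xi$ contains $\cA_{\lambda,\chi}$. By Proposition \ref{eta-prop},
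this basis diagonalizes the operator that multiplies the $\xi$-component by
$1/\eta(\xi,\nu)$, and the eigenvalues are
$c_{\mf j}C(\lambda)\Pl(\lambda,\chi,\nu)$. We expand the formula of Theorem \ref{DBS} in
this basis. Since
$\langle\hat f_w(\nu,k),m\cdot h\rangle=\langle\hat f_w(\nu,km),h\rangle$,
the $d_w$ translates give equal contributions after integration over $K$.
\qed

\begin{rem}
Polarization gives the matrix elements of $\Pi_P$, and so determines the projector onto
each series. The number $\langle\rho_{\mf l},\beta^\vee\rangle+\epsilon_\beta$ is even,
odd or half an odd integer. Accordingly, the factor of the real root $\beta$ in
(\ref{Pl}) is $\tanh\frac\pi2|\langle\nu,\beta^\vee\rangle|$,
$\coth\frac\pi2|\langle\nu,\beta^\vee\rangle|$ or $1$.
\end{rem}

\subsection{Proof of Proposition \ref{eta-prop}}

\pf
For an irreducible admissible $\xi$ with infinitesimal character $\Lambda$, write
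$$
|\eta(\xi,\nu)|^{-1}=t(\xi,\nu)\prod_{\beta\in\Delta(\mf n)}
\bigl|\langle\Lambda+\nu,\beta^\vee\rangle\bigr|.
$$
The product does not depend on the Cartan subalgebra or on the representative $\Lambda$,
because the Weyl group of $\mf m_{\BB C}$ preserves $\Delta(\mf n)$.
By (\ref{HC-product}), $t(\xi,\nu)$ is a constant times a product of tangents.

For our $\xi$, Proposition \ref{Aq-facts}(a) gives $\Lambda=-\lambda+\rho_{\mf l}$. This is
conjugate to $-\lambda-\rho_{\mf l}$ under the Weyl group of $\mf l_{\BB C}$. Since $\nu$ is
imaginary, the product above equals the first product in (\ref{Pl}).
It remains to show that $t(\xi,\nu)/c_{\mf j}$ is the second one.
We do this in two steps.

First we reduce to the case when $\lambda$ is far from the walls.
The module $F$ of Subsection \ref{translation} is a representation of the adjoint group of
$\mf m_{\BB C}$, and hence of $M$. The map of Proposition \ref{shift} is injective, and its
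formula gives an embedding of $(\mf m,K')$-modules
$\cA_{\lambda,\chi}\subset F\otimes\cA_{\lambda+\omega,\chi'}$ with $\chi'=\chi e^{-\omega}$.
Here $\chi'=\chi$ on $Z$, since $\omega$ vanishes on $\mf j_p$. Inducing from $M'$ to $M$,
we see that $\xi$ is a subquotient of $F\otimes\xi_1$ for some irreducible unitary $\xi_1$
containing $\cA_{\lambda+\omega,\chi'}$.

By the subquotient theorem, $\xi_1$ occurs in a representation $I(\delta,\zeta)$ attached to a
maximally split Cartan subalgebra. Then $\xi$ occurs in $I(\delta',\zeta+\varpi)$, where
$\varpi$ is a restricted weight of $F$ and $\delta'$ is contained in the tensor product of
$\delta$ with the corresponding weight space. For each real root $\beta$ of this Cartan
subalgebra,
$$
\delta'(z_\beta)=(-1)^{\langle\varpi,\beta^\vee\rangle}\,\delta(z_\beta).
$$
Thus the argument of each tangent in (\ref{HC-product}) changes by a multiple of $\pi$, and
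$t(\xi,\nu)=t(\xi_1,\nu)$. The second product in (\ref{Pl}) is also the same for
$(\lambda,\chi)$ and $(\lambda+\omega,\chi')$.

Now let $\lambda$ be far from the walls, and return to the Cartan subalgebra $\mf j$.
Let $\delta_0$ and $\zeta=\rho_{\mf l}|_{\mf a_{\mf l}}$ be as in Proposition
\ref{Aq-facts}(c). The group $Z$ is central in $M_{\mf j}$, and
$M'\cap M_{\mf j}=Z(M_0\cap M_{\mf j})$. By induction in stages, $\cA_{\lambda,\chi}$ occurs in
the representation of $M'$ induced from $\delta_1\otimes e^\zeta$, where $\delta_1$ extends
$\delta_0$ by a character $\chi_1$ of $Z$. Likewise $\xi$ occurs in some $I(\delta,\zeta)$
with $Z$ acting on $\delta$ by $\chi_1$. By (\ref{HC-product}) and (\ref{parity}), it suffices
to prove $\chi_1=\chi|_Z$.

The classes (\ref{phi-v}) form a $K'$-type $E'$ of $\cA_{\lambda,\chi}$. Its weight space of
weight $-\mu$ is the line through $\phi_{v_\mu}$. Evaluating this form at $k=1$, we see that
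$L'$ acts on the line by $\chi$. By Frobenius reciprocity there is a non-zero
$(K'\cap M_{\mf j})$-map $E'\to\delta_1$. We will show that it does not annihilate
$\phi_{v_\mu}$, which gives $\chi_1=\chi|_Z$.

Choose $Y\in i\mf t$ that is negative on $\Sigma^+$. The largest eigenvalue of $Y$ on $E'$ is
$-\mu(Y)$, and it is attained only on the line through $\phi_{v_\mu}$.
The image of $E'$ is stable under $K'\cap M_{\mf j}$. So it contains a
$(K\cap M_{\mf j})_0$-type of the discrete series of $(M_{\mf j})_0$ with Harish-Chandra
parameter $\Lambda_0=(-\lambda+\rho_{\mf l})|_{\mf j_k}$.
The roots of $\mf m_{\mf j}$ that are positive on $\Lambda_0$ either vanish on $Y$ or belong to
the opposite nilradical $\bar{\mf u}$. By Proposition \ref{Aq-facts}(d), the highest weight of
this type takes on $Y$ a value of at least
$$
-\lambda(Y)-\tfrac12\tr\bigl(\theta\circ\ad Y\,|\,\bar{\mf u}\cap\mf m_{\mf j,\BB C}\bigr).
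$$
The space $\bar{\mf u}\cap\mf m_{\mf j,\BB C}$ is the zero weight space of $\mf a_{\mf l}$ in
$\bar{\mf u}$, and $\theta$ interchanges the other weight spaces in pairs. So the trace may be
taken over all of $\bar{\mf u}$, and the bound equals
$(-\lambda-\rho+2\rho_c)(Y)=-\mu(Y)$. Therefore the image of $\phi_{v_\mu}$ is not zero.
\qed

\subsection{Examples}

Let $X=G_{\BB C}/G_{\BB R}$ with $G_{\BB R}$ split. Then $m_\alpha=2$, $m^c_\alpha=1$ and
$\mu=\lambda$. Theorem \ref{FJ-norm} and Weyl's dimension formula give
$$
\|\psi_\lambda\|^{-2}=\mathrm{const}\cdot\prod_{\alpha\in\Sigma^+}(\lambda,\alpha)\,
\frac{\Gamma(x_\alpha+1)}{\Gamma(x_\alpha+\frac12)},\qquad
x_\alpha=\frac{(\lambda+\rho_c,\alpha)}{(\alpha,\alpha)}.
$$
For the imaginary Lobachevski space, take $|\alpha|=1$ and $\lambda=n\alpha$ with
$n=1,2,\dots$. Then $C(\lambda)=\pi/n$, which accounts for the factor $1/n$ in the norms
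computed in \cite{FL}. The ratio in (\ref{norm-intro}) is
$\sqrt\pi\,\Gamma(n)/\Gamma(n+\frac12)$. This agrees with the direct calculation, which gives
$\int_{\BB R}(\cosh r)^{-2n}\,dr$.

Let $X$ be a group with a compact Cartan subgroup. All non-zero multiplicities equal $2$, so
$C(\lambda)=\prod_{\alpha\in\Sigma^+}\pi/(\lambda,\alpha)$. If $E_1$ is the lowest $K$-type of
the discrete series representation of the group, then $\dim E=(\dim E_1)^2$ and
$C_c(\mu+\rho_c)$ is proportional to $1/\dim E_1$. On the other hand,
$\|\psi_\lambda\|^{-2}$ is $\dim E_1$ times the formal degree. Theorem \ref{FJ-norm} thus
recovers Harish-Chandra's formal degree $\mathrm{const}\cdot\prod(\lambda,\alpha)$.

Finally, consider the continuous series of $X=SL(2,\BB R)$. The set $\Delta(\mf n)$ consists
of two real roots with $n_\beta=1$, and $\rho_{\mf l}=0$. If
$\langle\nu,\beta^\vee\rangle=2it$, then (\ref{Pl}) equals $(2t\tanh\pi t)^2$ or
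$(2t\coth\pi t)^2$, according to the sign $\chi(z_\beta)$.
For a group, (\ref{fourier}) is the operator Fourier transform composed with a standard
intertwining operator. That operator absorbs one of the two equal factors, and the other is
the density that appears in \cite{FL}.

\section{Appendix: Review of $c$-Functions and Derived Functor Modules}

\subsection{The $c$-Function}

The facts in this subsection, as well as the Cartan-Helgason theorem, can be found in
Chapters I, IV and V of \cite{He}.
Let $\Phi$ be a continuous function on $H^d$ such that $\Phi(hman)=a^{-2\rho_c}\Phi(h)$ for
$m\in K\cap H\cap L$, $a\in A^d$ and $n\in N^d\cap H^d$. Then
\begin{equation} \label{density}
\int_{K\cap H}\Phi(k)\,dk=\frac1{C_c(\rho_c)}\int_{\bar N_c}\Phi(\bar n)\,d\bar n.
\end{equation}
For strictly dominant $\lambda$ the integral (\ref{C-def}) converges, and the spherical
function $\Phi_\lambda(x)=\int_{K^d}e_\lambda(k^{-1}x)\,dk$ satisfies
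\begin{equation} \label{asymptotics}
a^{\rho-\lambda}\,\Phi_\lambda(a\cdot o)\longrightarrow C(\lambda)/C(\rho)
\qquad\text{as $a^\alpha\to\infty$ for all $\alpha\in\Sigma^+$.}
\end{equation}
By the theorem of Gindikin and Karpelevich, $C(\lambda)$ is the product over the indivisible
positive roots of the rank one integrals. With our measures these are
$$
\int_{\BB R^{m_\alpha}}\int_{\BB R^{m_{2\alpha}}}
\Bigl(\bigl(1+|\alpha|^2|x|^2\bigr)^2+4|\alpha|^2|y|^2\Bigr)
^{-\frac12(\lambda_\alpha+\frac12m_\alpha+m_{2\alpha})}\,dy\,dx.
$$
The integral over $y$ gives the factor of $2\alpha$ in (\ref{C-formula}), and the integral
over $x$ then gives the factor of $\alpha$.

\subsection{Intertwining Operators}

Let $\mf j=\mf j_k\oplus\mf j_p$ be any $\theta$-stable Cartan subalgebra of $\mf g$ with
$\mf a\subset\mf j_p$. Let $M_{\mf j}\exp\mf j_p$ be the Langlands decomposition of the
centralizer of $\mf j_p$. Take a discrete series representation $\delta$ of $M_{\mf j}$ with
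Harish-Chandra parameter $\Lambda_0$, and $\zeta\in(\mf j_p\cap\mf m)^*_{\BB C}$.
We denote by $I(\delta,\zeta)$ the representation of $M$ obtained from $\delta\otimes e^\zeta$
by normalized parabolic induction. For every irreducible subquotient $\xi$ of
$I(\delta,\zeta)$,
\begin{equation} \label{HC-product}
|\eta(\xi,\nu)|^{-1}=c_{\mf j}\prod_{\beta\in\Delta(\mf n)}
\bigl|\langle\Lambda_0+\zeta+\nu,\beta^\vee\rangle\bigr|
\prod_{\substack{\beta\in\Delta(\mf n)\\ \beta\ \mathrm{real}}}
\Bigl|\tan\frac\pi2\bigl(\langle\zeta+\nu,\beta^\vee\rangle+\epsilon_\beta(\delta)\bigr)\Bigr|.
\end{equation}
Here $(-1)^{\epsilon_\beta(\delta)}=(-1)^{n_\beta-1}\delta(z_\beta)$ in the notation
(\ref{z-beta}), and $c_{\mf j}>0$ depends only on $\mf j$ and the Haar measures of $N$ and
$\theta N$. This is Harish-Chandra's product formula \cite{HC} combined with induction in
stages; see also \cite[Section 10]{KS} and \cite[Section 3]{A}.

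\subsection{Derived Functor Modules}

The module $\cA_\lambda$ is the $s$-th derived Zuckerman functor of $\cM_\lambda$. In the
language of \cite{KV}, it is cohomologically induced from a unitary character in the fair
range. We say that $\lambda$ is {\em far from the walls} if all $(\lambda,\alpha)$,
$\alpha\in\Sigma^+$, are sufficiently large.

\begin{prop} \label{Aq-facts}
\begin{enumerate}
\item[(a)]
The module $\cM_\lambda$ is irreducible, the form $B$ on $\cA_\lambda$ is nondegenerate, and
$\cA_\lambda$ has infinitesimal character $-\lambda+\rho_{\mf l}$ {\rm\cite{EW,V1,KV}}.
\item[(b)]
If $\lambda$ is far from the walls, then $\cA_\lambda$ is irreducible and has a unique lowest
$K$-type, of extreme weight $-\mu$ {\rm\cite{VZ,KV}}.
\item[(c)]
In the notation of Subsection \ref{parameters}, let $\lambda$ be far from the walls.
Then $\cA_\lambda$ is a subquotient of the representation of $M_0$ induced from
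$\delta_0\otimes e^\zeta$. Here $\zeta=\rho_{\mf l}|_{\mf a_{\mf l}}$, and $\delta_0$ is a
discrete series representation of $M_0\cap M_{\mf j}$ with Harish-Chandra parameter
$(-\lambda+\rho_{\mf l})|_{\mf j_k}$ {\rm(\cite[Theorem 6.16]{VZ}, see also \cite{S})}.
\item[(d)]
Consider a discrete series representation of a connected group with Harish-Chandra parameter
$\Lambda_0$, and order the roots by $\Lambda_0$. The highest weight of each of its $K$-types is
$\Lambda_0+\rho_{nc}-\rho_{cpt}$ plus a sum of positive roots, where $\rho_{nc}$ and
$\rho_{cpt}$ are the half-sums of the noncompact and compact positive roots
{\rm\cite[Theorem 9.20]{Kn}}.
\end{enumerate}
\end{prop}

\end{document}
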